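\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{notation}{Notation}
\newtheorem*{examples}{Examples}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\bCP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Almost Ricci-flat four-manifolds]{The four-sphere is almost Ricci-flat, the rational elliptic surface is not}
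\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed manifold is almost Ricci-flat if it has metrics for which $|\Ric|\diam^2$ is arbitrarily small. We study such manifolds without a lower volume bound. We show that an almost Ricci-flat $4$-manifold with $2\chi=3|\sigma|$ is an infranilmanifold, or has fundamental group $1$, $\Z_2$ or $\Z_2\times\Z_2$ and a universal cover homeomorphic to the $K3$ surface. The proof uses almost parallel spinors. In the other direction, we show that all spheres of dimension at least $4$ are almost Ricci-flat. A simply connected spin $4$-manifold is homeomorphic to an almost Ricci-flat one if and only if $|\hat A|\leq 2$. In particular, the volume bound in the $K3$ theorem of Kapovitch and Lott cannot be removed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Euler characteristic and the signature of a closed oriented Ricci-flat $4$-manifold satisfy the Hitchin--Thorpe inequality $2\chi\geq 3|\sigma|$. Hitchin \cite{Hi} proved that in the case of equality the manifold is flat or is a quotient of the $K3$ surface by $1$, $\Z_2$ or $\Z_2\times\Z_2$. By a related argument, $K3$ is the only closed Ricci-flat spin $4$-manifold with $\hat A\neq0$.

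A closed manifold is called \emph{almost Ricci-flat} if for each $\ep>0$ it has a metric with $|\Ric|\diam^2\leq\ep$. It has \emph{almost nonnegative Ricci curvature} if for each $\ep>0$ it has a metric with $\Ric\cdot\diam^2\geq-\ep$. The problem of finding the almost Ricci-flat $4$-manifolds was taken up by Kapovitch and Lott \cite{KL} and by Lott \cite{Lo2}. Under the additional assumption $\vol\geq v\diam^4$, with $v>0$ fixed, it is shown in \cite{KL} that an almost Ricci-flat spin $4$-manifold with $\hat A\neq 0$ is diffeomorphic to $K3$.

We decide what happens to both rigidity statements when the volume may collapse: the first survives up to homeomorphism, and the second fails. Manifolds are smooth and connected throughout. The first result is the following.

\begin{theorem}\label{t.hitchin}
There is $\ep>0$ with the following property. If $(M,g)$ is a closed oriented $4$-manifold with $|\Ric|\diam^2\leq\ep$, then $2\chi(M)\geq3|\sigma(M)|$. If equality holds, then either
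\begin{enumerate}[{\rm (a)}]
\item $M$ is diffeomorphic to an infranilmanifold, or
\item $\pi_1(M)$ is $1$, $\Z_2$ or $\Z_2\times\Z_2$, and the universal cover of $M$ is homeomorphic to $K3$.
\end{enumerate}
\end{theorem}

The inequality is a well-known consequence of the Gauss--Bonnet formula. What is new is the case of equality.

\begin{corollary}\label{c.e1}
No smooth manifold homeomorphic to $4\CP$, or to the rational elliptic surface $\CP\#9\bCP$, is almost Ricci-flat.
\end{corollary}

If the Seiberg--Witten equations have solutions, a lower Ricci bound suffices. By a \emph{monopole class} we mean the first Chern class of a spin$^c$ structure for which the unperturbed equations are solvable for every metric.

\begin{theorem}\label{t.sw}
There is $\ep>0$ with the following property. Let $(M,g)$ be a closed oriented $4$-manifold with $\Ric\cdot\diam^2\geq-\ep$, and let $c\in H^2(M;\Z)$ be a monopole class with $c^2\geq0$. Then $c^2=0$. If $\sigma(M)<0$, then $2c=0$.
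\end{theorem}

\begin{corollary}\label{c.kahler}
The manifold underlying a minimal compact K\"ahler surface has almost nonnegative Ricci curvature if and only if it has a Riemannian metric with $\Ric\geq0$. This happens exactly when the surface is rational, ruled over an elliptic curve, or of Kodaira dimension zero.
\end{corollary}

When $2\chi>3|\sigma|$ there is much more freedom.

\begin{theorem}\label{t.exist}
The following manifolds are almost Ricci-flat:
\begin{enumerate}[{\rm (a)}]
\item the standard sphere $S^n$, for every $n\geq4$;
\item $k(S^2\times S^2)$ and $K3\#k(S^2\times S^2)$, for every $k\geq1$;
\item $a\CP\#b\bCP$, for $1\leq a\leq b\leq 2a$.
\end{enumerate}
\end{theorem}

This solves the simply connected spin case of the problem up to homeomorphism, and the whole simply connected case up to stabilization. Recall that $\hat A=-\sigma/8$ in dimension $4$.

\begin{corollary}\label{c.class}
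For a closed simply connected $4$-manifold $M$ the following are equivalent.
\begin{enumerate}[{\rm (a)}]
\item $M$ is not spin, or $|\sigma(M)|\leq16$.
\item $M\#k(S^2\times S^2)$ is almost Ricci-flat for all large $k$.
\item $M$ is homeomorphic to a manifold of almost nonnegative Ricci curvature.
\end{enumerate}
If $M$ is spin, they hold if and only if $M$ is homeomorphic to an almost Ricci-flat manifold.
\end{corollary}

The following examples show what the hypotheses are needed for.

\begin{examples}\
\begin{enumerate}[{\rm (1)}]
\item Infranilmanifolds are almost flat, and all three groups in Theorem~\ref{t.hitchin}(b) occur for Ricci-flat manifolds \cite{Hi}. So no case can be omitted.
\item The manifolds $4\CP$ and $\CP\#9\bCP$ have metrics with $\Ric>0$ \cite{SY}. Thus Theorem~\ref{t.hitchin} needs the upper Ricci bound.
\item LeBrun \cite{Le} showed that relatively minimal elliptic surfaces have metrics with bounded Ricci curvature and arbitrarily small volume. Hence $\diam^2$ cannot be replaced by $\vol^{1/2}$ in Theorems~\ref{t.hitchin} and~\ref{t.sw}.
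\item The Dolgachev surfaces are homeomorphic to $\CP\#9\bCP$ and have Yamabe invariant zero \cite{Le}. By Corollary~\ref{c.kahler} they do not have almost nonnegative Ricci curvature. So Corollary~\ref{c.class}(c) cannot be stated for diffeomorphisms.
\item The manifolds $K3\#k(S^2\times S^2)$ are spin and have $\hat A=2$. Hence the theorem of Kapovitch and Lott is false without the volume bound.
\item In dimensions $2$ and $3$, almost Ricci-flat means almost flat. Thus Theorem~\ref{t.exist}(a) fails for $n=2,3$.
\end{enumerate}
\end{examples}

The idea behind Theorems~\ref{t.hitchin} and~\ref{t.sw} is due to Ammann and Sprouse \cite{AS}. Eigensections with small eigenvalues are almost parallel. Once their number reaches the \emph{fixing dimension} of the underlying representation, their stabilizer is finite, and the bundle becomes trivial on a finite cover. In \cite{AS} the sectional curvature is bounded. Related estimates with curvature in $L^p$, $p>n/2$, are in \cite{ACGR}. We control only the curvature of $\Lambda^+$ or of a line bundle, and only in the critical norm $L^2$. We show that this is enough in dimension $4$. The required sections come from the index theorem for spinors of higher spin, so that no spin structure is needed.

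The proof of Theorem~\ref{t.exist} is independent of this and builds on Anderson's construction \cite{An}, in which a short circle is filled in by a Schwarzschild metric. Foscolo \cite{Fo} glued ALF spaces into collapsed circle bundles to produce metrics on $K3$. We use Taub--NUT spaces of both orientations, and the Kerr metric, which can fill in a circle with rotational holonomy. The flat manifold to which we apply the latter is known from the theory of $2$-knots \cite{Hil}. The earlier simply connected examples in dimension $4$ that we know of are $K3$ and other desingularizations of Ricci-flat orbifolds, as in \cite{BK}. To our knowledge, no sphere of dimension greater than one was known to be almost Ricci-flat.

Two questions remain. We do not prove that the universal cover in Theorem~\ref{t.hitchin}(b) is diffeomorphic to $K3$, although Theorem~\ref{t.sw} shows that it has no nonzero Seiberg--Witten basic class. We also do not decide whether $a\CP\#b\bCP$ is almost Ricci-flat for $2a<b<5a+4$.

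Section~\ref{s.est} contains the estimate for eigensections, and Section~\ref{s.fix} turns it into a reduction of the structure group. Theorem~\ref{t.sw} is proved in Section~\ref{s.line} and Theorem~\ref{t.hitchin} in Section~\ref{s.proof}. The constructions occupy Sections~\ref{s.surgery} and~\ref{s.exist}. One analytic lemma is deferred to the appendix.

\emph{The letter $C$ denotes constants that do not depend on the manifold or the connection, and $\tau$ denotes bounded functions, equally independent of them, with $\tau(x)\to0$ as $x\to0$.}

\section{Eigensections under an $L^2$ curvature bound}\label{s.est}

In Sections~\ref{s.est}--\ref{s.proof}, $(M,g)$ is a closed $4$-manifold with
\begin{equation}\label{e.standing}
\Ric\geq-1,\qquad \diam\leq1 .
\end{equation}

\begin{notation}
Let $\mu$ be the Riemannian measure divided by $\vol M$. All norms $\|\cdot\|_p$, and the mean value $\bar u$ of a function, refer to $\mu$. The Laplacian on functions is $\Delta=\na^*\na\geq0$.
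\end{notation}

We use three standard consequences of \eqref{e.standing}. The first is Bishop's bound $\vol M\leq C$. The second is Gallot's Sobolev inequality \cite{Ga}
\begin{equation}\label{e.sob}
\|u\|_4\leq C\|du\|_2+\|u\|_2 .
\end{equation}
By Kato's inequality it also holds for sections of a bundle with a metric connection. The third follows by Moser iteration, see \cite[Appendix~A]{AS}. If such a section satisfies $\operatorname{Re}\langle\na^*\na S,S\rangle\leq\lambda|S|^2$ pointwise, with $0\leq\lambda\leq1$, then
\begin{equation}\label{e.moser}
\|S\|_\infty\leq(1+\tau(\lambda))\|S\|_2 .
\end{equation}

In dimension $4$ an $L^2$ bound on $\Delta u$ just fails to bound $u$. The following substitute is proved in Appendix~\ref{s.app}.

\begin{lemma}\label{l.border}
Let $u$ be smooth and let $v\geq0$ be Lipschitz, with $|\Delta u|\leq v^2$. Then
\[
\|u-\bar u\|_\infty\leq C\bigl(\|dv\|_2^2+\|v\|_2^2\bigr).
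\]
\end{lemma}

Fix a compact Lie group $G$, a finite-dimensional unitary representation $V$ of $G$, and an integer $r\geq1$. Constants may depend on these data. Let $P\to M$ be a principal $G$-bundle with a connection, and let $F$ be the curvature of $E=P\times_GV$. A $G$-invariant function $\Phi$ on $V^r$ can be evaluated on an $r$-tuple $S$ of sections of $E$. This gives a function $\Phi(S)$ on $M$.

\begin{theorem}\label{t.osc}
There is $\eta_0\in(0,1]$ such that the following holds for $0<\eta\leq\eta_0$. Suppose that $\|F\|_2\leq\eta$, and that $S=(S_1,\dots,S_r)$ consists of $L^2$-orthonormal eigensections of $\na^*\na$ with eigenvalues at most $\eta^2$. Then $\|S_i\|_\infty\leq C$, and every $G$-invariant real polynomial $\Phi$ on $V^r$ satisfies
\[
\max\Phi(S)-\min\Phi(S)\leq C_\Phi\,\eta^2 .
\]
In particular $\|\langle S_i,S_j\rangle-\delta_{ij}\|_\infty\leq C\eta^2$.
\end{theorem}

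\begin{proof}
The bound on $S_i$ is \eqref{e.moser}. Let $\lambda_i$ be the eigenvalue of $S_i$, and consider the $E$-valued $1$-form $\alpha_i=\na S_i$. It satisfies
\[
\|\alpha_i\|_2^2=\lambda_i,\qquad d^\na\alpha_i=FS_i,\qquad (d^\na)^*\alpha_i=\lambda_iS_i .
\]
The Weitzenb\"ock formula on $E$-valued $1$-forms contains only $\Ric$ and $F$. Integrating it, we get
\[
\|\na\alpha_i\|_2^2\leq\|d^\na\alpha_i\|_2^2+\|(d^\na)^*\alpha_i\|_2^2+\|\alpha_i\|_2^2+C\int_M|F||\alpha_i|^2\,d\mu .
\]
The first three terms on the right are at most $C\eta^2$. By H\"older's inequality and \eqref{e.sob}, the last is at most $C\eta(\|\na\alpha_i\|_2^2+\eta^2)$. For small $\eta_0$ we conclude that
\begin{equation}\label{e.hess}
\|\na\alpha_i\|_2\leq C\eta .
\end{equation}

Put $u=\Phi(S)$. Since $\Phi$ is invariant, it is preserved by parallel transport. So for an orthonormal frame $e_1,\dots,e_4$,
\[
\Delta u=d\Phi_S(\na^*\na S)-\sum_{a=1}^4 d^2\Phi_S(\na_{e_a}S,\na_{e_a}S).
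\]
As $S$ is bounded, $|\Delta u|\leq v^2$ for $v=C_\Phi(\eta+\sum_i|\alpha_i|)$. By \eqref{e.hess} and Kato's inequality, $\|dv\|_2+\|v\|_2\leq C_\Phi\eta$. Lemma~\ref{l.border} now bounds the oscillation of $u$. For the last assertion take the real and imaginary parts of $\langle S_i,S_j\rangle$, whose mean value is $\delta_{ij}$.
\end{proof}

\section{Reduction to a finite structure group}\label{s.fix}

\begin{definition}[\cite{AS}]
The \emph{fixing dimension} of a faithful representation $V$ of $G$ is the least $r$ such that only finitely many elements of $G$ fix any given $r$-dimensional subspace pointwise.
\end{definition}

The next statement takes the place of \cite[Proposition~5.1]{AS}.

\begin{proposition}\label{p.reduce}
There is $\eta=\eta(G,V,r)>0$ such that, under the hypotheses of Theorem~\ref{t.osc}, the bundle $P$ has a reduction to a closed subgroup $\Gamma\subset G$ which fixes an $r$-dimensional subspace of $V$ pointwise. In particular, $\Gamma$ is finite if $V$ is faithful and $r$ is at least its fixing dimension.
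\end{proposition}

The reduction is not claimed to be compatible with the connection.

\begin{proof}
Suppose that there are counterexamples $(M_j,P_j,S^j)$ with $\eta_j\to0$. Regard $S^j$ as an equivariant map $P_j\to V^r$. All these maps take values in one compact set. Choose $p_j\in P_j$ and pass to a subsequence so that $S^j(p_j)\to w$. By Theorem~\ref{t.osc}, $w$ is an orthonormal $r$-frame. Let $\Gamma$ be its stabilizer.

Let $w'$ be any limit point of a sequence $S^j(q_j)$ with $q_j\in P_j$. By Theorem~\ref{t.osc}, $\Phi(w')=\Phi(w)$ for each invariant polynomial $\Phi$. These polynomials separate the orbits of a compact group, so $w'\in Gw$. Hence for large $j$ the whole image of $S^j$ lies in an invariant tubular neighborhood of $Gw$. Composing with the projection to $Gw$ gives a smooth equivariant map $P_j\to Gw\cong G/\Gamma$. The preimage of $w$ is a principal $\Gamma$-subbundle of $P_j$, a contradiction.
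\end{proof}

We will need the following representation of $\SO(3)=\mathrm{SU}(2)/\{\pm1\}$:
\begin{equation}\label{e.rep}
V_0=\C^2\otimes\Sym^5\C^2=\Sym^6\C^2\oplus\Sym^4\C^2 .
\end{equation}

\begin{lemma}\label{l.so3}
The fixing dimension of $V_0$ is $3$. A closed subgroup of $\SO(3)$ which fixes a $3$-dimensional subspace of $V_0$ pointwise has at most $12$ elements, each of order at most $3$.
\end{lemma}

\begin{proof}
A circle in $\SO(3)$ acts on the two summands with the simple weights $-3,\dots,3$ and $-2,\dots,2$. So the fixed space of the circle has dimension $2$, and so does the fixed space of a rotation by $2\pi/m$ with $m\geq4$. The subgroup therefore contains neither a circle nor such a rotation. It is thus finite, and is one of $1$, $\Z_2$, $\Z_3$, $\Z_2\times\Z_2$, $S_3$, $A_4$.
\end{proof}

\section{Harmonic spinors and line bundles}\label{s.line}

From now on $M$ is oriented. Consider a spin$^c$ structure, with a connection $A$ on its determinant line bundle. Its bundle $\Sigma^+$ of positive spinors has rank $2$. On $\Sigma^+$, the square of the Dirac operator differs from $\na^*\na+\scal/4$ by Clifford multiplication with $F_A^+/2$. Suppose that $\Ric\geq-\ep$ and $|F_A^+|\leq C\ep$, with $\ep$ small. Then integration and \eqref{e.moser} show that every harmonic section $\psi$ of $\Sigma^+$ satisfies
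\begin{equation}\label{e.spinor}
\|\na\psi\|_2^2\leq C\ep\|\psi\|_2^2,\qquad \|\psi\|_\infty\leq(1+\tau(\ep))\|\psi\|_2 .
\end{equation}
A first consequence is the known bound of Gromov and Gallot on the $\hat A$-genus, see \cite{Ga,Lo1}.

\begin{lemma}\label{l.gallot}
If $M$ is spin and $\Ric\geq-\ep$, with $\ep$ sufficiently small, then $|\sigma(M)|\leq16$.
\end{lemma}

\begin{proof}
Orient $M$ so that $\sigma\leq0$. Let $\psi_1,\dots,\psi_m$ be an orthonormal basis of the harmonic sections of $\Sigma^+$. The index theorem gives $m\geq|\sigma|/8$. Evaluation of harmonic sections at a point has rank at most $2$, and norm at most $1+\tau(\ep)$ by \eqref{e.spinor}. Hence $\sum_i|\psi_i|^2\leq2(1+\tau(\ep))^2$ everywhere. Integration gives $m\leq2$.
\end{proof}

\begin{proposition}\label{p.line}
There is $\ep>0$ such that the following holds. Let $\Ric\geq-\ep$, let $A$ be as above, and let $L$ be a Hermitian line bundle with a metric connection. Assume that
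\[
|F_A^+|\leq\ep,\qquad |F_L^+|\leq\ep,\qquad \|F_L\|_2\leq\ep ,
\]
and that the Dirac operator on $\Sigma^+\otimes L^k$ has positive index for $k=0,1,2$. Then $2c_1(L)=0$ in $H^2(M;\Z)$.
\end{proposition}

\begin{proof}
Choose harmonic sections $\psi_k$ of $\Sigma^+\otimes L^k$ with $\|\psi_k\|_2=1$. They satisfy \eqref{e.spinor}. Taking the inner product in $\Sigma^+$ gives sections $s_{kl}=\langle\psi_k,\psi_l\rangle$ of $L^{k-l}$, with $\|\na s_{kl}\|_2^2\leq C\ep$.

In a unitary trivialization of a fiber of $L$, the matrix $(s_{kl})$ is the Gram matrix of three vectors in $\C^2$. It has rank at most $2$, so
\[
\sum_{k,l}|s_{kl}|^2\geq\frac12\Bigl(\sum_k|\psi_k|^2\Bigr)^2 .
\]
The mean value of the right side is at least $9/2$. The three diagonal terms on the left contribute at most $3(1+\tau(\ep))^2$. For small $\ep$ there are therefore $k>l$ with $\|s_{kl}\|_2^2\geq1/6$.

It follows that the first eigenvalue of $\na^*\na$ on $L^{k-l}$ is at most $C\ep$. Apply Theorem~\ref{t.osc} with $G=\mathrm U(1)$, $r=1$ and $\eta=C\sqrt\ep$. The first eigensection has no zeros, so $L^{k-l}$ is trivial. Finally, $k-l\in\{1,2\}$.
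\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sw}]
Scale $g$ to have diameter $1$, and let $(A,\psi)$ solve the Seiberg--Witten equations. The maximum principle gives $|F_A^+|\leq C\max(0,-\min\scal)\leq C\ep$, see \cite[Chapter~5]{Mo}. By Chern--Weil theory,
\[
0\leq4\pi^2c^2=\vol M\,\bigl(\|F_A^+\|_2^2-\|F_A^-\|_2^2\bigr)\leq C\ep^2 .
\]
Thus the integer $c^2$ vanishes, and $\|F_A\|_2\leq C\ep$. Let $L$ be the determinant line bundle, with the connection $A$. The index on $\Sigma^+\otimes L^k$ is $((2k+1)^2c^2-\sigma)/8=-\sigma/8$. If $\sigma<0$, Proposition~\ref{p.line} gives $2c=0$.
\end{proof}

We will twice use the following theorem of Kapovitch and Wilking \cite{KW}.

\begin{theorem}\label{t.kw}
There are $\ep>0$ and $N\geq2$ such that the fundamental group of a closed $4$-manifold with $\Ric\cdot\diam^2\geq-\ep$ has a nilpotent subgroup of index at most $N$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{c.kahler}]
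The listed surfaces have metrics with $\Ric\geq0$. For Kodaira dimension zero this is Yau's theorem. The rational ones are diffeomorphic to $\CP$, $S^2\times S^2$ or $\CP\#\bCP$. Each of the two oriented $S^2$-bundles over $T^2$ has a flat $\SO(3)$-connection, and hence a locally product metric.

Conversely, let $M$ have almost nonnegative Ricci curvature. Theorem~\ref{t.kw} excludes ruled surfaces over curves of genus at least $2$. It remains to exclude Kodaira dimensions $1$ and $2$. In these cases $c=c_1(M)$ is a monopole class of infinite order with $c^2\geq0$, also when $b^+=1$; see \cite[Chapter~7]{Mo} and \cite{FM2}. By Theorem~\ref{t.sw}, $c^2=2\chi+3\sigma=0$ and $\sigma\geq0$. So $M$ is properly elliptic. Elliptic surfaces have $\chi\geq0$, hence $\chi=0$. The base orbifold of such a surface is hyperbolic, and its orbifold fundamental group is a quotient of $\pi_1(M)$ \cite{FM1}. This contradicts Theorem~\ref{t.kw}.
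\end{proof}

\section{Proof of Theorem~\ref{t.hitchin}}\label{s.proof}

Scale $g$ to have diameter $1$, and orient $M$ so that $\sigma\leq0$. Let $\Lambda^+$ be the bundle of self-dual $2$-forms. The Gauss--Bonnet and signature formulas give
\begin{equation}\label{e.gb}
p_1(\Lambda^+)[M]=2\chi+3\sigma=\frac1{4\pi^2}\int_M\Bigl(2|W^+|^2+\frac{\scal^2}{24}-\frac{|\Ric_0|^2}2\Bigr)d\!\vol ,
\end{equation}
where $\Ric_0$ is the trace-free Ricci tensor. This integer is at least $-C\ep^2$, so it is nonnegative for small $\ep$.

Suppose from now on that it is zero. Dividing \eqref{e.gb} by the volume, we get $\|W^+\|_2\leq C\ep$. The curvature of $\Lambda^+$ is made up of $W^+$, $\scal$ and $\Ric_0$. Therefore
\begin{equation}\label{e.small}
\|F^{\Lambda^+}\|_2\leq C\ep ,
\end{equation}
however small the volume may be.

\medskip\noindent\emph{The case $\sigma=0$.}
The same argument applies to the opposite orientation, so $\|\Rm\|_2\leq C\ep$. Chen, Wei and Ye \cite{CWY} proved that a closed $n$-manifold is diffeomorphic to an infranilmanifold if $\|\Rm\|_{L^{n/2}}C_S^2$ is less than a dimensional constant. Here the norms are not normalized, and $C_S$ is the best constant in
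\[
\|u\|_{L^{2n/(n-2)}}\leq C_S\|du\|_{L^2}+(\vol M)^{-1/n}\|u\|_{L^2}.
\]
By \eqref{e.sob} we have $C_S\leq C(\vol M)^{-1/4}$. Hence $\|\Rm\|_{L^2}C_S^2\leq C\ep$, and (a) holds.

\medskip\noindent\emph{The case $\sigma<0$.}
We first find a spin cover of bounded degree.

\begin{lemma}\label{l.cover}
The signature of $M$ is divisible by $4$. There is a connected regular cover $M'\to M$ on which $\Lambda^+$ is trivial, whose deck group has at most $12$ elements, each of order at most $3$.
\end{lemma}

\begin{proof}
Let $\Sigma^\pm$ be the spinor bundles of local spin structures. The bundles $E^\pm=\Sigma^\pm\otimes\Sym^5\Sigma^+$ come from representations of $\SO(4)$. So they are defined on all of $M$, as is the twisted Dirac operator $D\colon\Gamma(E^+)\to\Gamma(E^-)$. Moreover $E^+=P\times_{\SO(3)}V_0$, where $P$ is the oriented orthonormal frame bundle of $\Lambda^+$ and $V_0$ is given by \eqref{e.rep}.

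The index of $D$ is given by the usual formula, whether or not $M$ is spin; compare \cite[Section~6]{AHS}. The Chern character of $\Sym^5\Sigma^+$ is $6$ plus a rational multiple of $p_1(\Lambda^+)$, and this class vanishes by \eqref{e.gb}. Hence
\[
\ind D=6\hat A(M)=-\tfrac34\,\sigma .
\]
It follows that $4$ divides $\sigma$ and that $\dim\ker D\geq3$.

The endomorphism $D^*D-\na^*\na$ is the sum of $\scal/4$ and Clifford multiplication by the curvature of $\Sym^5\Sigma^+$. By \eqref{e.small} its $L^2$ norm is at most $C\ep$. For $S\in\ker D$, inequality \eqref{e.sob} therefore gives
\[
\|\na S\|_2^2\leq C\ep\|S\|_4^2\leq C\ep\bigl(\|\na S\|_2^2+\|S\|_2^2\bigr).
\]
By the min-max principle, $\na^*\na$ has three eigenvalues on $E^+$ which are at most $C\ep$.

Apply Proposition~\ref{p.reduce} with $r=3$ and $\eta=C\sqrt\ep$. We get a reduction of $P$ to a finite group $\Gamma$ as in Lemma~\ref{l.so3}. Let $M'$ be a component of the reduced bundle. It is a regular cover of $M$ whose deck group is a subgroup of $\Gamma$, and the pullback of $P$ to $M'$ has a tautological section.
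\end{proof}

Since $w_2(M')=w_2(\Lambda^+)=0$, the manifold $M'$ is spin. We claim that it is simply connected.

A connected $d$-sheeted cover of $M$ has diameter at most $2d$. Let $N$ be the constant of Theorem~\ref{t.kw}. We choose $\ep$ so small that the results of Section~\ref{s.line} apply, after rescaling, to all covers of $M$ with at most $12N$ sheets.

As $\sigma(M')<0$, Rokhlin's theorem and Lemma~\ref{l.gallot} give $\sigma(M')=-16$. A $d$-sheeted cover of $M'$ is spin and has signature $-16d$. By Lemma~\ref{l.gallot} again, $\pi_1(M')$ has no proper subgroup of index at most $N$. Hence $\pi_1(M')$ is nilpotent by Theorem~\ref{t.kw}. It has no subgroup of index $2$, so $H_1(M';\Z)$ is finite of odd order.

The torsion subgroup of $H^2(M';\Z)$ is isomorphic to $H_1(M';\Z)$. Each of its elements is the Chern class of a flat Hermitian line bundle $L$. The spin Dirac operator twisted by $L^k$ has index $2$ for all $k$. Proposition~\ref{p.line} gives $2c_1(L)=0$, and thus $c_1(L)=0$. So $H_1(M';\Z)=0$. A nilpotent group with trivial abelianization is trivial, which proves the claim.

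Now $2\chi(M')=-3\sigma(M')=48$. The intersection form of $M'$ is thus even, of rank $22$ and signature $-16$. By Freedman's theorem \cite{Fr}, $M'$ is homeomorphic to $K3$. The deck group $\pi_1(M)$ has order $16/|\sigma(M)|$, which divides $4$, and it has no element of order $4$. This proves (b). \qed

\medskip
Corollary~\ref{c.e1} follows, since the manifolds in it are simply connected and have $(\chi,|\sigma|)=(6,4)$ and $(12,8)$.

\section{Surgery on short circles}\label{s.surgery}

Let $S^1_\delta$ be the circle of length $2\pi\delta$, with angular coordinate $\theta$. We use the following complete Ricci-flat metrics; see \cite{An,GH,Pa}.

The \emph{Schwarzschild metric} on $\R^2\times S^{n-1}$, $n\geq3$, is
\begin{equation}\label{e.schw}
U^{-1}dr^2+\delta^2U\,d\theta^2+r^2g_{S^{n-1}},\qquad U=1-(r_0/r)^{n-2},
\end{equation}
where $r\geq r_0=(n-2)\delta/2$.

Let $\omega$ be the standard connection form on the Hopf bundle $S^3\to S^2$, with period $2\pi$ on the fibers. Put $\nu=\delta/4$ and consider
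\begin{equation}\label{e.nut}
U^{-1}dr^2+\delta^2U\,\omega^2+(r^2-\nu^2)g_{S^2},\qquad U=\frac{r^2-2mr+\nu^2}{r^2-\nu^2}.
\end{equation}
For $m=\nu$ and $r\geq\nu$ this is the \emph{Taub--NUT metric} on $\C^2$. For $m=5\nu/4$ and $r\geq2\nu$ it is the \emph{Taub--bolt metric} on the blow-up of $\C^2$ at the origin.

The \emph{Kerr metric} on $\R^2\times S^2$, with parameters $m,a>0$, is
\begin{equation}\label{e.kerr}
\begin{split}
\Xi\Bigl(\frac{dr^2}{Q}+d\vartheta^2\Bigr)&+\frac Q\Xi\bigl(dt+a\sin^2\vartheta\,d\varphi\bigr)^2\\
&+\frac{\sin^2\vartheta}\Xi\bigl((r^2-a^2)d\varphi-a\,dt\bigr)^2 .
\end{split}
\end{equation}
Here $\Xi=r^2-a^2\cos^2\vartheta$, $Q=r^2-2mr-a^2$, and $r\geq r_+=m+\sqrt{m^2+a^2}$. The metric closes up smoothly at $r=r_+$ under the identifications $(t,\varphi)\sim(t,\varphi+2\pi)\sim(t+\beta,\varphi+\gamma)$, where
\begin{equation}\label{e.twist}
\beta=\frac{2\pi(r_+^2-a^2)}{\sqrt{m^2+a^2}},\qquad \gamma=\frac{2\pi a}{\sqrt{m^2+a^2}} .
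\end{equation}
In the coordinates $x_1+ix_2=\sqrt{r^2-a^2}\,e^{i\varphi}\sin\vartheta$ and $x_3=r\cos\vartheta$, it equals $dx^2+dt^2+h$ with
\[
h=\frac{2mr\,\Xi}{Q\,(r^2-a^2)}\,dr^2-\frac{2mr}\Xi\bigl(dt+a\sin^2\vartheta\,d\varphi\bigr)^2 .
\]
The Cartesian coefficients of $h$ do not depend on $t$, and their derivatives of order $j$ are $O(|x|^{-1-j})$ as $|x|\to\infty$. So the end is asymptotic to the quotient of $\R^3\times\R$ by the screw motion with angle $\gamma$ and translation length $\beta$.

All the gluing rests on one observation. Fix a connection form $\omega$ on a principal circle bundle over a compact Euclidean domain. In a local trivialization $\omega=d\theta+A$, and with $t=\delta\theta$ we have
\[
dx^2+\delta^2\omega^2=dx^2+(dt+\delta A)^2 .
\]
This is $O(\delta)$-close to the Euclidean metric in $C^2$. The same holds for \eqref{e.schw} and \eqref{e.nut} over a fixed annulus $\rho\leq r\leq2\rho$. Thus \emph{an interpolation between such metrics, by a fixed cutoff function of $x$, has curvature $O(\delta)$}. Moreover, the regions $r\leq2\rho$ in these models have diameter at most $C\rho$ for small $\delta$.

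\begin{definition}
A closed $4$-manifold is \emph{admissible} if for every $k\geq1$ there are a number $D$, a Euclidean ball $B\subset\R^3$, and metrics $g_\delta$ for all small $\delta>0$, such that $\diam g_\delta\leq D$, $\sup|\Ric(g_\delta)|\to0$ as $\delta\to0$, and $g_\delta$ contains $k$ disjoint isometric copies of $B\times S^1_\delta$.
\end{definition}

Admissible manifolds are almost Ricci-flat.

\begin{proposition}\label{p.s4}
The sphere $S^4$ is admissible.
\end{proposition}

\begin{proof}
The orbifold with underlying space $S^3$ and cone angle $2\pi/3$ along the figure-eight knot is Euclidean \cite{Du}. So the $3$-fold cyclic cover $Y$ of $S^3$ branched over this knot is a closed flat manifold, and a generator $\phi$ of the deck group is an isometry. (The manifold $Y$ is the Hantzsche--Wendt manifold.) Let $p$ be a fixed point of $\phi$. On a small ball $B_{3\rho}(p)$, the map $\phi$ is a Euclidean rotation by $2\pi/3$.

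Put $\ell=2\pi\delta/3$ and form the flat mapping torus
\[
T_\delta=(Y\times\R)\big/\bigl((y,t)\sim(\phi y,t+\ell)\bigr).
\]
Take $a=1$ and $m=\sqrt8$ in \eqref{e.kerr}. Then $\gamma=2\pi/3$ by \eqref{e.twist}. Multiply the metric by $(\ell/\beta)^2$, and the coordinates $x,t$ by $\ell/\beta$. The region $\rho\leq|x|\leq2\rho$ is then identified with the part of $T_\delta$ over the corresponding annulus around $p$. By the decay of $h$, the two metrics on this region differ by $O(\delta)$ in $C^2$.

Remove the part of $T_\delta$ over $B_\rho(p)$, insert the region $|x|\leq2\rho$ of the scaled Kerr metric, and interpolate with a fixed cutoff function of $|x|$. The resulting metric has curvature $O(\delta)$ over the annulus and is Ricci-flat elsewhere. Its diameter stays bounded as $\delta\to0$, because the set $\{r\leq R\}$ in \eqref{e.kerr} has diameter $O(R)$ for large $R$.

Choose $k$ small balls of equal radius in $Y\setminus B_{3\rho}(p)$ whose $3k$ images under $\id$, $\phi$ and $\phi^2$ are disjoint. They give $k$ copies of $B\times S^1_\delta$.

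It remains to identify the manifold. It is obtained by attaching $D^2\times S^2$ to the mapping torus of $\phi$ on $Y\setminus B_\rho(p)$. By Zeeman's theorem \cite{Ze}, this mapping torus is the exterior in $S^4$ of the $3$-twist spin of the figure-eight knot. There are two ways of attaching $D^2\times S^2$ to the exterior of a $2$-knot. They give $S^4$ and the Gluck twist of $S^4$ along the knot. Gordon \cite{Go} proved that the Gluck twist along any twist-spun knot is diffeomorphic to $S^4$. So we obtain $S^4$ in either case.
\end{proof}

\begin{lemma}\label{l.k3}
The $K3$ surface is admissible.
\end{lemma}

\begin{proof}
This is the Kummer construction. Fix a flat torus $T^3$. The orbifold $(T^3\times S^1_\delta)/\{\pm1\}$ has $16$ singular points. For small $\delta$, the balls of radius $\delta$ around them are disjoint and isometric to balls in $\C^2/\{\pm1\}$. Replace each by a piece of the minimal resolution with the Eguchi--Hanson metric of scale $s$. This metric differs from the flat one by $O(s^4r^{-4})$, with the corresponding decay of derivatives. Cutting off between the radii $\delta/2$ and $\delta$ creates curvature $O(s^4\delta^{-6})$. Take $s=\delta^2$. Small balls in $T^3$ away from the fixed points of $-1$ give the copies of $B\times S^1_\delta$.
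\end{proof}

\begin{proposition}\label{p.sum}
If $M$ is simply connected and admissible, then so are
\[
M\#(S^2\times S^2),\qquad M\#\CP\#\bCP,\qquad M\#\CP\#2\bCP .
\]
\end{proposition}

\begin{proof}
Consider the two circle actions on $S^4\subset\C^2\times\R$ given by
\[
(e^{i\theta}z_1,z_2,y)\qquad\text{and}\qquad(e^{i\theta}z_1,e^{i\theta}z_2,y).
\]
Let $Z_1$ and $Z_2$ be the complements of invariant open tubular neighborhoods of a free orbit of the respective action. Both are diffeomorphic to $D^2\times S^2$, and both have boundary equivariantly diffeomorphic to $S^2\times S^1$. We replace one copy of $B\times S^1_\delta$ in $M$ by $Z_1$ or by $Z_2$, using an equivariant identification of the boundaries.

\emph{The metrics.} The action on $Z_1$ rotates the factor $D^2$. So we can use \eqref{e.schw} with $n=3$, cut off to the flat metric over an annulus in $B$.

The quotient $Z_2/S^1$ is a $3$-ball, with two interior points $p_\pm$ coming from the poles of $S^4$. We identify it with $\overline B$. Away from $p_\pm$ we have a principal circle bundle, which restricts to the Hopf bundle on small spheres around $p_\pm$, up to a reflection. Choose a connection $\omega$ which is the standard Hopf connection near $p_\pm$ and the product connection near $\partial B$. Over fixed small balls around $p_\pm$ use \eqref{e.nut}, with $r=|x-p_\pm|$. Elsewhere use $dx^2+\delta^2\omega^2$, and interpolate over annuli. The Taub--NUT metric at both points gives a metric on $Z_2$. The Taub--bolt metric at one of them gives a metric on the blow-up of $Z_2$ at that pole.

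In all cases the new part has Ricci curvature $O(\delta)$ and bounded diameter. The other copies of $B\times S^1_\delta$ are untouched. Hence the new manifolds are admissible.

\emph{The topology.} Inserting $Z_1$ or $Z_2$ is a surgery on a null-homotopic circle. The result is therefore $M\#(S^2\times S^2)$ or $M\#\CP\#\bCP$, and these two are diffeomorphic if $M$ is not spin \cite[Section~5.2]{GS}.

Suppose that $M$ is spin. The first action is a noncontractible loop in $\SO(5)$ and the second is a contractible one. So only the second lifts to the spin structure of $S^4$. Consequently $Z_1$ and $Z_2$ induce the two different spin structures on $S^2\times S^1$. The complement of $B\times S^1_\delta$ in $M$ is simply connected, and its unique spin structure extends over exactly one of them. Thus both connected sums occur.

Finally, the reflection $y\mapsto-y$ commutes with the second action and exchanges the poles. So the complex orientations defined by the action at the two poles are opposite. Blowing up the appropriate pole adds a summand $\bCP$. Since $(S^2\times S^2)\#\bCP\cong\CP\#2\bCP$, this gives the third manifold, whichever connected sum $Z_2$ produces.
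\end{proof}

\section{Proof of Theorem~\ref{t.exist} and Corollary~\ref{c.class}}\label{s.exist}

\begin{proof}[Proof of Theorem~\ref{t.exist}]
Part (b) follows from Proposition~\ref{p.s4}, Lemma~\ref{l.k3} and Proposition~\ref{p.sum}. For (c), start with $S^4$. Apply the second operation of Proposition~\ref{p.sum} $2a-b$ times and the third $b-a$ times.

For (a) we show by induction that $S^n$ has metrics, each flat on some open set, with $|\Ric|\diam^2$ arbitrarily small. For $n=4$ this is Proposition~\ref{p.s4}. Let $g$ be such a metric on $S^n$, with $\diam\leq1$ and $|\Ric|\leq\ep$. Choose a Euclidean ball $B_{3\rho}$ in it. In $S^n\times S^1_\delta$ replace $B_{2\rho}\times S^1_\delta$ by the region $r\leq2\rho$ of \eqref{e.schw}, interpolating over $\rho\leq r\leq2\rho$. The new manifold is
\[
(D^n\times S^1)\cup(S^{n-1}\times D^2)=\partial(D^n\times D^2)=S^{n+1}.
\]
For $\delta$ sufficiently small, depending on $g$ and $\rho$, it has $|\Ric|\leq\ep$, and its diameter is bounded by a constant independent of $g$. It is flat over $B_{3\rho}\setminus B_{2\rho}$. This completes the induction.
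\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.class}]
A simply connected $4$-manifold is spin exactly when its intersection form is even. This property and $|\sigma|$ are unchanged by homeomorphisms and by adding $S^2\times S^2$. So each of the other conditions implies (a), by Lemma~\ref{l.gallot}.

Assume (a), and orient $M$ so that $\sigma\leq0$. Let $H$ be the hyperbolic form. If $M$ is spin, then $\sigma\in\{0,-16\}$ by Rokhlin's theorem. The intersection form is then $lH$ with $l\geq0$, or $2(-E_8)\oplus lH$, where $l\geq3$ by Donaldson's theorems \cite{Do1,Do2}. These are the forms of $S^4$, of $K3$, and of the manifolds in Theorem~\ref{t.exist}(b). By \cite{Fr}, $M$ is homeomorphic to one of them. This gives the last assertion and (c).

If $M$ is not spin, its form is diagonal, by the classification of indefinite forms and by \cite{Do1}. So $M$ is homeomorphic to some $a\CP\#b\bCP$ with $a\leq b$. This manifold has a metric with $\Ric>0$ \cite{SY}, which gives (c).

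By Wall's theorem \cite{Wa}, closed simply connected $4$-manifolds with isomorphic intersection forms become diffeomorphic after adding enough copies of $S^2\times S^2$. Hence for all large $k$, the manifold $M\#k(S^2\times S^2)$ is diffeomorphic to a manifold in Theorem~\ref{t.exist}(b) or to $(a+k)\CP\#(b+k)\bCP$. Since $b+k\leq2(a+k)$ for large $k$, this proves (b).
\end{proof}

\appendix

\section{A borderline estimate for the Laplacian}\label{s.app}

The argument below is Maz'ya's truncation method. It amounts to the Lorentz space embedding $W^{1,2}\subset L^{4,2}$, with a constant that does not depend on the volume.

\begin{proof}[Proof of Lemma~\ref{l.border}]
Let $p_t(x,y)$ be the heat kernel with respect to $\mu$. Under \eqref{e.standing}, the Li--Yau estimate \cite{LY} and the Bishop--Gromov inequality give $p_t\leq Ct^{-2}$ for $t\leq1$. The first nonzero eigenvalue of $\Delta$ is bounded below \cite{Ga}, so $|p_t-1|$ decays at a uniform exponential rate for $t\geq1$. Thus $|p_t-1|\leq Ct^{-2}$ for all $t>0$.

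Fix $x$ and put $K(y)=\int_0^\infty|p_t(x,y)-1|\,dt$. For every measurable set $A$,
\[
\int_AK\,d\mu\leq\int_0^\infty\min\bigl(2,\,Ct^{-2}\mu(A)\bigr)\,dt\leq C\mu(A)^{1/2}.
\]
Since $\Delta u$ has mean zero,
\[
u(x)-\bar u=\int_0^\infty\!\!\int_M(p_t(x,y)-1)\,\Delta u(y)\,d\mu(y)\,dt .
\]
Decomposing $\{v>0\}$ into the sets $\{2^j<v\leq2^{j+1}\}$, we obtain
\begin{equation}\label{e.dyadic}
|u(x)-\bar u|\leq\int_MKv^2\,d\mu\leq C\sum_{j\in\Z}4^j\,\mu(\{v>2^j\})^{1/2}.
\end{equation}

Let $v_j=\min\bigl(\max(v-2^{j-1},0),\,2^{j-1}\bigr)$. This function equals $2^{j-1}$ on $\{v>2^j\}$. So by \eqref{e.sob},
\[
4^{j-1}\mu(\{v>2^j\})^{1/2}\leq\|v_j\|_4^2\leq C\bigl(\|dv_j\|_2^2+\|v_j\|_2^2\bigr).
\]
The $v_j$ are nonnegative and add up to $v$, so $\sum_jv_j^2\leq v^2$. Also $\sum_j|dv_j|^2\leq|dv|^2$ almost everywhere. Summing over $j$ and inserting the result in \eqref{e.dyadic} proves the lemma.
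\end{proof}

\end{document}
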